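# Diagonal cubic surfaces have retract rational universal torsors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a diagonal cubic surface over a field of characteristic zero. We show that every universal torsor over $X$ with a rational point is retract rational. Over a number field, the rational points of $X$ are exhausted by finitely many families in ten free parameters.

## 1. Introduction

**1.1.** —— A smooth cubic surface $X$ with a rational point is unirational [Ko]. In general, it is not rational, and a unirational parametrization misses some of the rational points. It is a classical problem to describe all of them [Ma].

J.-L. Colliot-Thélène and J.-J. Sansuc proposed to use the *universal torsors* $\mathscr T\to X$ for this. These are varieties of dimension nine. Over a number field, finitely many of them account for all the rational points of $X$. The question is whether a universal torsor with a rational point is rational [CS2, §2.8].

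For the arithmetic applications, *retract rationality* is enough. This means that the inclusion of some dense open subset of $\mathscr T$ factors through an open subset of an affine space.

**1.2.** —— Rationality is known for the torsors over Châtelet surfaces [CSS]. Y. Tschinkel and Z. Zhang [TZ] recently proved it for del Pezzo surfaces of degree four, which covers the cubic surfaces with a rational line. In degrees two and one, even retract rationality may fail [SI].

Less is known for cubic surfaces of Picard rank one, of which the diagonal surfaces [CKS] are the standard examples. P. Swinnerton-Dyer [SD] proved weak approximation away from finitely many places. His result implies that finitely many families in two parameters never suffice. Manin's question about R-equivalence on one particular 2-adic diagonal surface was answered only in [KSH].

**1.3.** —— This article treats the surfaces
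$$X\colon\ a_0T_0^3+a_1T_1^3+a_2T_2^3+a_3T_3^3=0,\qquad a_0a_1a_2a_3\neq0,$$
over an arbitrary field $k$ of characteristic zero. We prove the following.

i) Every universal torsor over $X$ with a $k$-rational point is retract rational (Theorem 6.3).

ii) If $k$ is a number field, then $X(k)=\bigcup_i\varphi_i(U_i(k))$ for finitely many morphisms $\varphi_i\colon U_i\to X$, with $U_i\subseteq\mathbf A^{10}_k$ open (Theorem 6.4).

We do not decide whether the torsors are rational.

**1.4.** —— In the spirit of D. Saltman's criterion [Sa], we lift points from the residue field of a discrete valuation ring. Zero-cycles are easy to lift. We reduce them to triples of points without losing control of the special fiber. A degenerate curve of genus two then lifts the residual point of a tangent line. Finally, on a diagonal surface, a general point is composed of three such residual points.

Reducing zero-cycles on curves with assigned double points is a technique of D. Coray and Colliot-Thélène, cf. [CT2] and C. Voisin's refinement [Vo]. A different way to pass from a zero-cycle to a conjugate pair of points appears in the work of V. Alexeev and S. Schreieder [AS]. The calculus of secants and tangents is that of [Ma] and [SD].

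## 2. Liftable cycles

In Sections 2 to 4, $X$ is any smooth cubic surface over a field $k$ of characteristic zero such that $X(k)\ne\emptyset$.

**2.1. Notation.** —— i) Let $R\supset k$ be a discrete valuation ring with uniformizer $\pi$ and residue field $\kappa$. It is not assumed to be henselian.

ii) As $X$ is unirational [Ko], there is an étale morphism $\psi\colon V\to X$ from a non-empty open $V\subseteq\mathbf A^2_k$. Put $\mathscr P:=\psi(V(k))$. Then $\mathscr P^n$ is Zariski dense in $X_\kappa^n$. Further, every point of $X(R/\pi^2)$ that reduces to a point of $\mathscr P$ lifts to $X(R)$.

iii) "General" means outside a proper closed subset, which may depend on all previous choices.

iv) A finite scheme is *curvilinear* if its tangent spaces have dimension at most one. By Bertini's theorem, a curvilinear subscheme of a smooth projective surface or threefold lies on smooth complete intersection curves of all large degrees. These may be chosen to avoid finitely many other points.

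**2.2. Definitions.** —— a) A finite reduced subscheme $Z\subset X_\kappa$ is *liftable* if it is the special fiber of a closed subscheme $\mathscr Z\subset X_R$, finite and flat over $R$. Then $\mathscr Z$ is étale over $R$.

b) A point $x\in X(\kappa)$ is *admissible* if it is rationally equivalent on $X_\kappa$ to a zero-cycle defined over $k$.

**2.3. Remarks.** —— i) In a), it suffices to have a morphism $\mathscr Z\to X_R$ that is a closed immersion on the special fiber. This follows from Nakayama's lemma.

ii) Suppose that a line not contained in $X_\kappa$ cuts out $Z+y$, where $Z$ is reduced of degree two. If $Z$ is liftable, then so is $y$. Indeed, $\mathscr Z$ spans a line over $R$, and the residual intersection of that line with $X_R$ is a section.

**2.4. Lemma.** —— *Let $L$ be the group of zero-cycles on $X_\kappa$ generated by the liftable subschemes. Then $L$ contains all admissible points.*

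**Proof.** Cycles defined over $k$ belong to $L$. We have to show the same for rationally trivial cycles.

A *form* will be a non-zero section of some $\mathscr O_{X_\kappa}(d)$. For forms $c,f$ without common component, let $[c,f]$ be the cycle of the finite scheme $V(c,f)$. This symbol is symmetric and takes products to sums. If $V(c,f)$ is reduced, we lift it by lifting the coefficients. We claim that $[c,f]\in L$ in every case.

*First step.* The curve $V(c)$ is smooth.

Write $[c,f]=D_1+\dots+D_r$ with each $D_i$ reduced. Choose forms $h_i$ that cut out reduced divisors $D_i+A_i$ on $V(c)$, the $A_i$ being mutually disjoint. The quotient $h_1\cdots h_r/f$ is regular on $V(c)$. As $H^1(X,\mathscr O(j))=0$ for all $j$, it is the restriction of a form $h$. Now $[c,f]=\sum_i[c,h_i]-[c,h]$, and every term on the right is reduced.

*Second step.* $V(c,f)$ is curvilinear.

At each point of $V(c,f)$, one of the two curves is smooth. Hence, for general forms $s,a$ of suitable large degrees, both $s$ and $c':=cs+fa$ define smooth curves. The first step applies to $[c,f]=[c',f]-[s,f]$.

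*Third step.* The general case.

We use induction on the total length of $V(c,f)$ at its non-curvilinear points. Let $y$ be such a point. Choose a smooth curve $V(l)$ of large degree that meets $V(c,f)$ only in $y$. On it, $c$ and $f$ cut out divisors $ry+A$ and $r'y+A'$, with $y\notin A,A'$. By symmetry, assume $r\le r'$.

Choose a smooth curve $V(u)$ of large degree that contains $A$ and misses $V(c,f)$. Then $uf/c$ is regular on $V(l)$. Therefore, $uf-vc=lf'$ for certain forms $v,f'$. This gives
$$V(c,lf')=V(c,u)\sqcup V(c,f),\qquad [c,f]=[c,l]+[c,f']-[c,u].$$
The cycles $[c,l]$ and $[c,u]$ lie in $L$ by the first step. The scheme $V(c,u)$ is curvilinear, and $V(c,f')\subseteq V(c,lf')$ has smaller length at $y$ than $V(c,f)$. Thus $[c,f']\in L$ by induction.

*Fourth step.* Conclusion.

Let $\phi$ be a non-zero rational function on an integral curve $C\subset X_\kappa$. Choose $c$ vanishing on $C$ with multiplicity one. By the Chinese remainder theorem, there are forms $f,h$ of equal degree, both coprime to $c$, such that $f/h$ restricts to $\phi$ on $C$ and to $1$ on the other components of $V(c)$. Then $\operatorname{div}\phi=[c,f]-[c,h]\in L$. □

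**2.5. Lemma.** —— a) *Let $\mathscr S$ be smooth and projective over $R$, the special fiber $S$ being a geometrically rational surface. Let $\mathscr L$ be a line bundle on $\mathscr S$ and $\mathscr W\subset\mathscr S$ a finite flat subscheme with special fiber $W$. Suppose that $W$ lies in the smooth locus of a curve $C\in|\mathscr L|_S|$ and that $H^1(C,\mathscr L(-W))=0$. Then $C$ lifts to a flat relative curve in $|\mathscr L|$ containing $\mathscr W$.*

b) *Let $\mathscr C$ be a smooth projective curve over $R$ and $D$ an effective divisor on the special fiber $C$. If $\mathscr O_C(D)$ extends to $\mathscr C$ and $H^1(C,\mathscr O(D))=0$, then $D$ lifts to a relative effective divisor.*

**Proof.** If an $R$-flat coherent sheaf on a projective $R$-scheme has no $H^1$ on the special fiber, then all its sections over the special fiber lift. This proves b). For a), apply it to $\mathscr I_{\mathscr W}\otimes\mathscr L$ and use the sequence
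$$0\to\mathscr O_S\to\mathscr I_W\otimes\mathscr L\to\mathscr L|_C(-W)\to0.\qquad\square$$

## 3. Triples of points

**3.1. Lemma.** —— *Let $x\in X(\kappa)$ be admissible. Then there is a finite reduced subscheme $D\not\ni x$ such that $D$ and $x+D$ are both liftable.*

**Proof.** By Lemma 2.4, $x$ is a sum of liftable subschemes, taken with signs. Form the disjoint union of the lifts for each sign. We obtain finite étale $R$-schemes $\mathscr Z_+,\mathscr Z_-$ mapping to $X_R$, whose special fibers satisfy $Z_+\cong\{x\}\sqcup Z_-$ over $X_\kappa$. Each of their points maps isomorphically to its image.

Take a function on $Z_+$ with distinct integer values at the distinct points. Restrict it to $Z_-$, and lift the two functions to $\mathscr Z_+$ and $\mathscr Z_-$. This embeds both schemes into $Y_R$, for $Y:=X\times\mathbf P^1$, in such a way that $Z_+=\{x\}\sqcup Z_-$ inside $Y_\kappa$.

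Choose $y\in X(k)$ outside the image of $Z_+$ and a subscheme $\varepsilon\subset X\times\{0\}$ of length two, supported at $(y,0)$. The scheme-theoretic union $\mathscr W:=\mathscr Z_+\cup\mathscr Z_-\cup\varepsilon_R$ is finite and flat over $R$. Its special fiber $W$ has length at most two at each geometric point, so it is curvilinear.

Fix a very ample sheaf on $Y$. For $d\gg0$, two general sections of $\mathscr I_W(d)$ define a smooth, geometrically connected curve $C$. They lift to sections of $\mathscr I_{\mathscr W}(d)$, which define a smooth relative curve $\mathscr C\supset\mathscr W$. The curve $C$ meets $\{y\}\times\mathbf P^1$ only in $(y,0)$, where it contains $\varepsilon$. Hence $C\to X_\kappa$ is a closed immersion over a neighborhood of $y$.

For $m\gg0$, let $D\in|\mathscr O_C(m)|$ be general. Then $x+D$ is reduced and embeds into $X_\kappa$. Apply Lemma 2.5.b) to the sheaves $\mathscr O_{\mathscr C}(m)$ and $\mathscr O_{\mathscr C}(m)(\mathscr Z_+-\mathscr Z_-)$. □

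**3.2. Lemma.** —— *Let $S$ be a smooth projective geometrically rational surface over $\kappa$ and $W\subset S$ a finite subscheme containing a $\kappa$-point $x$. Suppose that $W$ lies on a smooth, geometrically connected curve $C_0\in|\mathscr L|$ of genus $g\ge1$. Put $N:=\mathscr L^2-g+1$ and assume*
$$g\le n,\qquad \deg W+n+1\le N.$$
*Then, for general $p_1,\dots,p_n\in S(\kappa)$ and $P:=p_1+\dots+p_n$, there is a smooth curve $C\in|\mathscr L|$ through $W+P$ such that*
$$H^1(C,\mathscr L(-W-P-p_n))=0,\qquad H^1(C,\mathscr O(x+P-p_n))=0.$$

**Proof.** First, take general geometric points $p_i$ of $C_0$. As $n\ge g$, the first sheaf is a general line bundle of degree at least $g-1$. Its $H^1$ vanishes. The second group vanishes because $h^0(\omega_{C_0}(-x))=g-1\le n-1$.

Now consider the open subset of $S^n$ where the $p_i$ are distinct, avoid $W$, and satisfy $H^1(S,\mathscr I_{W+P}\otimes\mathscr L)=0$. It contains the tuple just chosen. Over it, the curves through $W+P$ form the projectivization of a vector bundle. The properties required define a non-empty open subset of that space. Its image in $S^n$ is open, and its non-empty fibers over $\kappa$-points contain $\kappa$-points. □

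**3.3. Proposition.** —— *Let $x\in X(\kappa)$ be admissible. Then $x+p_1+p_2$ is liftable for general $p_1,p_2\in\mathscr P$.*

**Proof.** Let $(A_n)$ be the assertion that $x+p_1+\dots+p_n$ is liftable for general $p_1,\dots,p_n\in\mathscr P$. A smooth curve in $|\mathscr O_X(d)|$ has genus $g_d:=\frac32d(d-1)+1$. For this linear system, $N=g_d+3d-1=g_{d+1}-1$.

*First step.* $(A_n)$ holds for $n=g_d$ and $d\gg0$.

Let $\mathscr D$ and $\mathscr D'$ lift the schemes $D$ and $x+D$ of Lemma 3.1. The special fiber $W$ of $\mathscr D\cup\mathscr D'$ is curvilinear. For $d\gg0$, Lemma 3.2 applies to $W$, $\mathscr L=\mathscr O(d)$ and $n=g_d$. By Lemma 2.5.a), the resulting curve $C$ has a lift containing $\mathscr D\cup\mathscr D'$ and the constant scheme $P_R$. The sheaf $\mathscr O(\mathscr D'-\mathscr D+P_R)$ restricts to the non-special sheaf $\mathscr O_C(x+P)$. Hence $x+P$ is liftable.

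*Second step.* A linear system adapted to $n\ge3$.

Let $d\geq2$ be minimal such that $n\le g_{d+1}-3$, and put $\delta:=\max(0,g_d-n)$. Then $\delta\le2$. As $g_2=4$, we have $\delta\le1$ when $d=2$.

Blow up $\delta$ general $k$-points of $X$. This yields a del Pezzo surface $S$ of degree $3-\delta$. For the ample sheaf $\mathscr L:=\mathscr O(d-2)\otimes\omega_S^{-2}$, one finds
$$g=g_d-\delta\le n,\qquad N=g_{d+1}-1-3\delta.$$
We have $n+2\le N$. For $\delta=0$, this is the choice of $d$. For $\delta>0$, it says $2\delta+3\le3d$, which is true.

The sections of $\mathscr L$ vanishing at $x$ have the reduced point $x$ as their base scheme. Indeed, $\mathscr L$ is very ample for $d=2$. For $d\ge3$, use the planes through $x$ and the fact that $|\omega_S^{-2}|$ has no base points. Thus $x$ lies on a smooth member of $|\mathscr L|$, and Lemma 3.2 applies to $W=x$.

*Third step.* $(A_n)$ implies $(A_{n-1})$ for $n\ge3$.

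Take general $p_1,\dots,p_n\in\mathscr P$. Let $C\subset S_\kappa$ be the curve provided by the second step and $\mathscr Z\subset S_R$ a lift of $x+P$. Being étale, $\mathscr Z$ has a unique $R/\pi^2$-point $z$ over $p_n$. Let $v\ne0$ be a tangent vector of $C$ at $p_n$. By 2.1.ii), there is a section $\tilde p$ such that
$$\tilde p\equiv z+\pi v\pmod{\pi^2}.$$

Over the completion of $R$, choose local coordinates $s_1,s_2$ such that the branch of $\mathscr Z$ is $(0,0)$ and $v=\partial/\partial s_1$. Then $\tilde p=(\pi a,\pi^2b)$, with $a$ a unit. The ideal of $\mathscr Z\cup\tilde p$ is generated by $as_2-\pi bs_1$ and $s_1(s_1-\pi a)$. It reduces to $(s_2,s_1^2)$.

Consequently, the special fiber of $\mathscr Z\cup\tilde p$ is the divisor $x+P+p_n$ on $C$. By Lemma 2.5.a), $C$ has a lift containing $\mathscr Z$ and $\tilde p$. Lemma 2.5.b), applied to $\mathscr O(\mathscr Z-\tilde p)$, shows that $x+p_1+\dots+p_{n-1}$ is liftable. A general $(n-1)$-tuple from $\mathscr P$ extends to a general $n$-tuple. This proves $(A_{n-1})$, and $(A_2)$ follows by descending induction. □

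## 4. Tangent lines

**4.1. Notation.** —— If a line not contained in $X_\kappa$ cuts out $x+y+z$, we write $z=x\circ y$. For $x=y$, this depends on the tangent line chosen. On a smooth plane section with hyperplane class $H$, one has $x\circ y\sim H-x-y$.

For fixed $x$, the map $y\mapsto x\circ y$ is a birational involution. The tangent plane at a general point $y$ does not contain $x$.

**4.2. Theorem** (Lifting the residual point of a tangent). —— *Let $x\in X(\kappa)$ be admissible. Let $\ell\not\subset X_\kappa$ be a line over $\kappa$ that cuts out $2x+y$. Then $y$ is liftable.*

**Proof.** If $x$ is liftable, we simply lift the tangent line. Assume that it is not.

*First step.* Two plane cubics.

Let $o\in\mathscr P$ be general. The plane $\Pi_1$ through $\ell$ and $o$ cuts out a smooth cubic $C_1$, on which $2x\not\sim2o$.

Next, let $p_1,p_2\in\mathscr P$ be general. By Proposition 3.3, $Z:=x+p_1+p_2$ has a lift $\mathscr Z$. The plane $\Pi_2$ through $o,p_1,p_2$ cuts out a smooth cubic $C_2$, on which $2p_1+2p_2\not\sim4o$. The line $m:=\Pi_1\cap\Pi_2$ misses $Z$ and meets $X$ in a reduced scheme $o+B$.

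Define $y_1\in C_1(\kappa)$ and $y_2\in C_2(k)$ by
$$y_1\sim2x-o,\qquad y_2\sim2p_1+2p_2-3o.$$
Both are different from $o$. The map $(p_1,p_2)\mapsto y_2$ is dominant. We may therefore assume that the tangent plane at $y_2$ does not contain $y_1$.

*Second step.* A curve of genus two.

Lift $m$ to a line over $R$ through the constant section $o$. Its residual intersection with $X_R$ is an étale lift of $B$. Let $\mathscr S$ be the blow-up of $X_R$ along that lift, and put $\mathscr L:=\omega_{\mathscr S/R}^{-2}$.

The strict transforms of $C_1$ and $C_2$ are anticanonical and meet transversally in the single point $o$. Thus $C:=C_1+C_2$ is a curve of arithmetic genus two in $|\mathscr L|$, and $\mathscr L|_{C_i}\cong\mathscr O(2o)$. In the exact sequence
$$0\to\mathscr O_{C_1}(o-x)\to\mathscr L|_C(-Z)\to\mathscr O_{C_2}(2o-p_1-p_2)\to0,$$
the outer terms are non-trivial of degree zero. They have no cohomology. By Lemma 2.5.a), $C$ has a lift $\mathscr C\supset\mathscr Z$.

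*Third step.* The generic fiber of $\mathscr C$ is smooth.

The completed local ring at $o$ is $\widehat R[[u,v]]/(uv-e)$ for some $e\in\pi\widehat R$. Suppose $e=0$. Then the normalization of $\mathscr C_{\widehat R}$ is smooth over $\widehat R$ with special fiber $C_1\sqcup C_2$. It is therefore disconnected.

Hence the geometric generic fiber of $\mathscr C$ has two components. They contain one and two points of $\mathscr Z$, respectively. The point that is alone on its component is Galois invariant. It is thus defined over the fraction field of $R$, and it specializes to $x$. This contradicts our assumption.

*Fourth step.* $y_1+y_2$ is liftable.

The line bundle $\mathscr M:=\mathscr O_{\mathscr C}(2\mathscr Z)\otimes\mathscr L^{-1}$ has degree two. By Riemann–Roch, it is represented on the generic fiber by an effective divisor.

The minimal resolution of $\mathscr C$ replaces $o$ by a reduced, possibly empty, chain of rational curves. Let $\mathscr D$ be the closure of our divisor on this regular model. Then $\mathscr O(\mathscr D)$ differs from the pull-back of $\mathscr M$ by a vertical divisor. Every vertical divisor restricts to a multiple of $o$ in $\operatorname{Pic}(C_i)$. Hence
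$$\mathscr D|_{C_1}\sim2x+j_1o,\qquad\mathscr D|_{C_2}\sim2p_1+2p_2+j_2o$$
for certain integers $j_1,j_2$.

By the first step, neither of these effective divisors is a multiple of $o$. In particular, neither is zero. But $\mathscr D$ has degree two on the whole special fiber. So both divisors have degree one, and they are equal to $y_1$ and $y_2$. Thus $\mathscr D\to X_R$ is a lift of $y_1+y_2$.

*Fifth step.* Conclusion.

We apply Remark 2.3.ii) three times. First, $z:=y_1\circ y_2$ is liftable. Next, $y_2$ is a $k$-point different from $z$, so $y_1=y_2\circ z$ is liftable. Finally, $o\circ y_1$ is liftable. On $C_1$, we have $o\circ y_1\sim H-2x\sim y$. □

**4.3. Corollary.** —— *Call a point of $X(\kappa)$* good *if it is admissible and liftable. Let a line not contained in $X_\kappa$ cut out $x+y+z$. Then $z$ is good in each of the following cases.*

i) *$x=y$ is admissible.*

ii) *$x$ and $y$ are good.*

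**Proof.** The class of a line section is defined over $k$, so $z$ is admissible. Use Theorem 4.2 if $x=y$, and Remark 2.3.ii) otherwise. □

## 5. Diagonal surfaces

From now on, $X$ is diagonal, as in 1.3, and $X(k)\neq\emptyset$.

**5.1. Notation.** —— For a primitive cube root of unity $\zeta$, consider the automorphisms
$$\theta_1:=\operatorname{diag}(\zeta,\zeta^2,1,1),\quad\theta_2:=\operatorname{diag}(1,\zeta^2,\zeta,1),\quad\rho:=\theta_2\theta_1=\operatorname{diag}(\zeta,\zeta,\zeta,1).$$
Each orbit $x,\rho x,\rho^2x$ lies on a line through $(0:0:0:1)\notin X$.

**5.2. Lemma.** —— *Let $\theta$ be $\theta_1$ or $\theta_2$, and let $z\in X$ be general. Then $\theta z\circ\theta^2z$ is the residual point of a tangent line at $z$. This line is defined over the same field as $z$.*

**Proof.** By symmetry, take $\theta=\theta_1$. Use the coordinates $s_i:=T_i/z_i$. The plane $s_2=s_3$ cuts out a smooth cubic
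$$\alpha s_0^3+\beta s_1^3+\gamma s_2^3=0,\qquad\alpha+\beta+\gamma=0,$$
with $z=(1:1:1)$. The point $w:=(\beta-\gamma:\gamma-\alpha:\alpha-\beta)$ lies on this cubic. It lies on the tangent $\alpha s_0+\beta s_1+\gamma s_2=0$ at $z$. It also lies on the chord $s_0+s_1+s_2=0$ through $\theta z$ and $\theta^2z$. For general $z$, the ratio $\alpha:\beta$ is general, and $w$ differs from $z$, $\theta z$ and $\theta^2z$. □

**5.3. Theorem** (Lifting points). —— *Suppose that $k$ is algebraically closed in $\kappa$. Then every admissible point $x\in X(\kappa)$ is liftable.*

**Proof.** *First step.* $\zeta\in k$, and $x$ lies in a suitable dense open subset of $X$.

The points $u:=\rho x$, $v:=\theta_1u$ and $u':=\theta_2v=\rho^2x$ are admissible. In the coordinates $s_i:=T_i/u_i$, we have
$$u=(1:1:1:1),\quad v=(\zeta:\zeta^2:1:1),\quad u'=(\zeta:\zeta:\zeta:1),\quad x=(\zeta^2:\zeta^2:\zeta^2:1).$$
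All four lie in the plane $\zeta s_0+\zeta^2s_1+s_2=0$. For general $x$, this is a general plane through $(0:0:0:1)$. It cuts out a smooth cubic. On that curve, put
$$A:=u\circ v,\qquad B:=v\circ u',\qquad E:=v\circ v.$$

Lemma 5.2, applied to $\theta_1^2u$ and $\theta_2^2v$, shows that $A$ and $B$ are residual points of tangents at admissible points. So is $E$. By Corollary 4.3.i), all three are good. By Corollary 4.3.ii), $(A\circ B)\circ E$ is good. But
$$(A\circ B)\circ E\sim A+B-E\sim(H-u-v)+(H-v-u')-(H-2v)=H-u-u'\sim x.$$
Hence $x$ is good.

*Second step.* $\zeta\in k$, and $x$ is arbitrary.

For general $p\in\mathscr P$, the first step applies to $p\circ x$. Therefore, $x=p\circ(p\circ x)$ is good.

*Third step.* $\zeta\notin k$.

Then $\zeta\notin\kappa$, and $R':=R\otimes_kk(\zeta)$ is a discrete valuation ring with residue field $\kappa(\zeta)$. Renumber the coordinates so that $x_3\ne0$. Then $\rho x$ and $\rho^2x$ are distinct and conjugate over $\kappa$.

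By the previous steps, applied over $k(\zeta)$, the point $\rho x$ lifts to $X(R')$. The corresponding morphism $\operatorname{Spec}R'\to X_R$ is a lift of the conjugate pair. By Remark 2.3.ii), $x=\rho x\circ\rho^2x$ is liftable. □

## 6. Universal torsors

**6.1. Facts.** —— Let $G$ be the torus with character group $\widehat G=\operatorname{Pic}(X_{\bar k})$, and let $q\colon\mathscr T\to X$ be a universal torsor under $G$. We use the following known results.

i) $\mathscr T$ is smooth and geometrically integral of dimension nine. Further, $\bar k[\mathscr T]^*=\bar k^*$ and $\operatorname{Pic}(\mathscr T_{\bar k})=0$ [CS2, §2.1].

ii) If $U$ is smooth and geometrically integral, with $\bar k[U]^*=\bar k^*$ and $\operatorname{Pic}(U_{\bar k})=0$, then $H^1(U,G)=H^1(k,G)$ [CS2, Théorème 1.5.1].

iii) Every point of $X(k)$ lifts to a $k$-point of some universal torsor. Over a number field, only finitely many isomorphism classes of universal torsors have a $k$-point [CS2, §§2.3, 2.7].

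iv) For every field $K\supseteq k$, any two points of $q(\mathscr T(K))$ are rationally equivalent on $X_K$. Indeed, for a geometrically rational surface with a rational point, the characteristic homomorphism $A_0(X_K)\to H^1(K,G)$ is injective [CT1, Proposition 4]. It is given by evaluating a universal torsor [CS1]. Here, $A_0$ is the Chow group of zero-cycles of degree zero.

**6.2. Proposition.** —— *Suppose $\mathscr T(k)\ne\emptyset$. Then there are dense open subsets $\mathscr T_0\subseteq\mathscr T$ and $U\subseteq\mathbf A_k^{10}$ such that $q|_{\mathscr T_0}$ factors as*
$$\mathscr T_0\xrightarrow{\ j\ }U\xrightarrow{\ \varphi\ }X.$$

**Proof.** $\mathscr T$ is birational to a hypersurface in $\mathbf A^{10}_k$. Let $R$ be the local ring of $\mathbf A^{10}_k$ at the generic point of this hypersurface. Its residue field is $\kappa=k(\mathscr T)$, in which $k$ is algebraically closed.

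Let $x\in X(\kappa)$ be the image of the generic point of $\mathscr T$. By 6.1.iv), it is rationally equivalent to the image of a $k$-point of $\mathscr T$. By Theorem 5.3, it lifts to $X(R)$. Such a lift is a rational map $\varphi\colon\mathbf A^{10}\dashrightarrow X$ that is defined at the generic point of the hypersurface and agrees there with $q$. □

**6.3. Theorem** (Retract rationality). —— *Let $X$ be a diagonal cubic surface over a field $k$ of characteristic zero. Then every universal torsor $\mathscr T$ over $X$ with $\mathscr T(k)\neq\emptyset$ is retract rational over $k$.*

**Proof.** In Proposition 6.2, take for $U$ the full domain of definition of $\varphi$. Its complement in $\mathbf A^{10}$ has codimension at least two.

*First step.* The units on $\mathscr T_0$.

By 6.1.i), the Galois module $M:=\bar k[\mathscr T_0]^*/\bar k^*$ is the group of divisors on $\mathscr T_{\bar k}$ supported outside $\mathscr T_0$. This is a permutation module. By Shapiro's lemma and Hilbert's Theorem 90, there is a Galois equivariant splitting
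$$\bar k[\mathscr T_0]^*=\bar k^*\oplus M.$$
Let $Q$ be the torus with character group $M$. It is the unit group of an étale algebra, hence open in an affine space. The splitting defines a morphism $e\colon\mathscr T_0\to Q$.

*Second step.* $\varphi$ lifts to a morphism $\sigma\colon U\to\mathscr T$.

By 6.1.ii), the torsor $\varphi^*\mathscr T$ comes from a class in $H^1(k,G)$. This class vanishes on $\mathscr T_0$, because $j^*\varphi^*\mathscr T=q^*\mathscr T$. Consider the maps
$$H^1(k,G)\to H^1\big(k,\operatorname{Hom}(\widehat G,\bar k[\mathscr T_0]^*)\big)\to H^1(\mathscr T_0,G).$$
The first is injective by the splitting, and the second by the Hochschild–Serre spectral sequence. Thus $\varphi^*\mathscr T$ is trivial.

*Third step.* Conclusion.

The points $t$ and $\sigma(j(t))$ lie in the same fiber of $q$. Hence $t=c(t)\cdot\sigma(j(t))$ for a morphism $c\colon\mathscr T_0\to G$. This morphism corresponds to an equivariant homomorphism $\widehat G\to\bar k^*\oplus M$. Its two components give a point $c_0\in G(k)$ and a homomorphism $h\colon Q\to G$ such that $c(t)=c_0\,h(e(t))$.

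The inclusion of $\mathscr T_0$ is therefore the composition of
$$\mathscr T_0\to U\times Q,\quad t\mapsto(j(t),e(t)),\qquad\text{and}\qquad U\times Q\to\mathscr T,\quad(u,w)\mapsto c_0\,h(w)\cdot\sigma(u).$$
As $U\times Q$ is open in an affine space, the assertion follows. □

**6.4. Theorem** (Parametrization). —— *Let $X$ be a diagonal cubic surface over a number field $k$. Then there are finitely many open subsets $U_i\subseteq\mathbf A_k^{10}$ and morphisms $\varphi_i\colon U_i\to X$ such that*
$$X(k)=\bigcup_i\varphi_i(U_i(k)).$$

**Proof.** We may assume $X(k)\ne\emptyset$. Apply Proposition 6.2 to each of the finitely many universal torsors with a $k$-point. Let $X_0$ be the intersection of the dense open sets $q(\mathscr T_0)$.

Let $x\in X_0(k)$. For one of these torsors, the fiber over $x$ is isomorphic to $G$. Tori are unirational, so this fiber contains a point $t\in\mathscr T_0(k)$. Then $x=\varphi(j(t))$. Thus finitely many maps $\varphi$ cover $X_0(k)$.

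For $p\in X(k)$, let $X_p\subset X$ be the complement of the tangent plane at $p$. The map $\tau_p\colon x\mapsto p\circ x$ is an involution of $X_p$. A given closed point of $X$ lies in $\tau_p(X_0\cap X_p)$ for general $p$. Hence finitely many of these open sets cover $X$. The corresponding maps $\tau_p\circ\varphi$, defined on $\varphi^{-1}(X_p)$, cover $X(k)$. □

**6.5. Remarks.** —— i) Over a number field, the usual arithmetic consequences follow. The torsors in Theorem 6.3 satisfy weak approximation, since $U\times Q$ does. The set of R-equivalence classes in $X(k)$ is finite, since each $\varphi_i(U_i(k))$ lies in a single class.

ii) The proof does not give formulas for the $\varphi_i$. It starts from the rational equivalence in 6.1.iv), whose existence rests on Hilbert's Theorem 90 for $K_2$.

iii) The diagonal form is used only in Section 5. We do not know whether Theorem 5.3 holds for all smooth cubic surfaces.

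## 7. Examples

**7.1. Example.** —— The surface
$$T_0^3+2T_1^3+3T_2^3+4T_3^3=0$$
over $\mathbb Q$ contains the point $(1:-1:-1:1)$. The ratios $a_0a_1/a_2a_3$, $a_0a_2/a_1a_3$ and $a_0a_3/a_1a_2$ are $\frac16$, $\frac38$ and $\frac23$. None of them is a cube. Therefore, the surface has Picard rank one and $\operatorname{Br}(X)/\operatorname{Br}(\mathbb Q)\cong\mathbb Z/3\mathbb Z$ [Ma, CKS].

In particular, $X$ itself is not retract rational. By Theorem 6.4, its rational points are nevertheless given by finitely many parametric solutions.

**7.2. Example.** —— One parametric solution need not suffice. Consider
$$T_0^3+T_1^3+T_2^3+2T_3^3=0$$
over $\mathbb Q$. As in [Ma], the cyclic algebra $\big(2,\frac{T_0+\zeta T_1}{T_0+T_1}\big)_\zeta$ is unramified on $X_{\mathbb Q(\zeta)}$, because the divisor of the function is a norm from $\mathbb Q(\zeta,\sqrt[3]2)$.

Its value at $(1:0:-1:0)$ is trivial. Its value at $(0:1:-1:0)$ is $(2,\zeta)_\zeta$, which is non-trivial since $\zeta$ is not a cube in $\mathbb F_4$. By symmetry, these two points and $(1:-1:0:0)$ lie in three different rational equivalence classes. Hence at least three maps are needed in Theorem 6.4.
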